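\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\sS}{\mathscr S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
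\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sm}{\mathsf m}
\newcommand{\sI}{\mathsf S}
\newcommand{\M}{{\rm M}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{On the volumes of local models over ramified extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the Iwahori local models of Shimura varieties for groups $\Res_{K/F}H$, where $H$ is split and $K/F$ is totally ramified, possibly wildly. For every finite extension $L$ of the reflex field, we compute the $p$-adic volume of the set of $O_L$-points with a given reduction. These volumes are the coefficients of a central element of a double affine Hecke algebra. This element is obtained from Kottwitz's test function by applying Cherednik's automorphisms along the resolution of the plane curve $\Spec(O_K\otimes O_L)$. We deduce that, over extensions of the splitting field, the volume of the integral points of the Shimura variety is a polynomial in the ramification index, whose constant term gives the semisimple Lefschetz number.
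\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{}
This paper computes $p$-adic volumes on integral models of Shimura varieties at primes of bad reduction. Let $L$ be a $p$-adic field with residue field $k$ of cardinality $q$. On a smooth model of relative dimension $d$, the $O_L$-points above any $k$-point have volume $q^{-d}$, so that volumes, point counts and traces of Frobenius carry the same information. At Iwahori level they differ. The traces of Frobenius on nearby cycles are given by a central element of the affine Hecke algebra, as conjectured by Kottwitz and proved in \cite{HN}, \cite{PZ}, \cite{Le}, \cite{HR}. The volumes depend on the ramification of $L$, and the usual way to compute them is to find a smooth or semi-stable model first.

One source of such models is the theory of splitting models, which Pappas and Rapoport \cite{PR} introduced for ramified Weil restrictions. These require a base change and need not be semi-stable. For example, Bijakowski, Zachos and Zhao \cite{BZZ} show that their spin splitting models for ramified unitary groups are flat, normal and Cohen-Macaulay, but are semi-stable only in small signature. Pappas conjectures that regular models with normal crossings always exist over the reflex ring; see \cite{YZZ} for recent cases. We know no construction for arbitrary wild ramification. The prior question of whether a point lifts to $O_L$ at all was raised by Haines and Stroh. For split groups, Li \cite{Li1} proves that all points lift once $L$ is sufficiently ramified, and in \cite{Li2} he finds the optimal bound for ${\rm GL}_n$ and ${\rm GSp}_{2g}$.

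We determine all the volumes, for all $L$, in the case of Weil restrictions of split groups, without resolving the model. The answer is a version of Kottwitz's formula in which the \emph{double} affine Hecke algebra appears, and in which ramification acts through the projective action of ${\rm SL}_2(\ZZ)$ on this algebra.

\subsection{}
We now describe the setting. Let $F$ be a $p$-adic field, with $p$ arbitrary, and let $K/F$ be totally ramified of degree $e$. Let $H$ be a split simple adjoint group with cocharacter lattice $\Lambda$, Weyl group $W$ and extended affine Weyl group $\wt W$. Choose a minuscule (possibly zero) dominant coweight $\mu_j$ of $H$ for each embedding $j:K\to\bar F$. Let $E$ be the reflex field and let $\M$ be the Iwahori local model of $(\Res_{K/F}H,(\mu_j))$ over $O_E$. Write $d$ for its relative dimension.

For every finite extension $L/E$, a determinant line bundle on $\M$ defines a measure $\vol_L$ on $\M(O_L)$; see \S\ref{measure}. For a point $\bar\xi\in\M(k)$ in the Iwahori orbit indexed by $w\in\wt W$, put
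\[
\phi_L(w)=q^d\,\vol_L\{\xi\in\M(O_L)\mid \xi\text{ reduces to }\bar\xi\}.
\]
Put $\phi_L(w)=0$ if this orbit is not contained in $\M$.

Let $\cH$ be the affine Hecke algebra with parameter $q$ and standard basis $T_w$, and let $z_\mu\in\cH$ be the Bernstein element. Over the Galois closure $K'$ of $K$, Kottwitz's function is $q^{d/2}\prod_jz_{\mu_j}$. The double affine Hecke algebra $\HH\supset\cH$ has a basis $X^\lambda T_w$ with $\lambda\in\Lambda$, $w\in\wt W$, and two automorphisms $\tau_+,\tau_-$. It has a second parameter $\kappa$, which we set equal to $1$ in this introduction. For $\Phi\in\HH$, let $\Phi|_{X=1}\in\cH$ be obtained by replacing each $X^\lambda T_w$ by $T_w$. For coprime positive integers $a,b$, define automorphisms $\gamma_{a,b}$ by
\[
\gamma_{1,1}=\tau_+,\qquad \gamma_{a,b}=\tau_+\gamma_{a-b,b}\ \ (a>b),\qquad \gamma_{a,b}=\tau_-\gamma_{a,b-a}\ \ (a<b).
\]

\subsection{}
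Our main result is as follows.

\begin{Theorem}\label{main}
For every finite extension $L/E$ there is a central element $\Phi_L\in\HH$ such that
\[
\sum_w\phi_L(w)\,T_w=q^{d/2}\,\Phi_L|_{X=1}.
\]
It is computed from the $z_{\mu_j}$ by the recursion of Theorem \ref{blowup}, which follows the blow-ups that resolve the plane curve $\Spec(O_K\otimes_{O_F}O_L)$. Moreover:
\begin{itemize}
\item[a)] $\Phi_L$ is the product of the central elements attached to the branches of this curve.
\item[b)] If $L\supset K'$ and $m=e(L/K)$, then $\Phi_L=\tau_+^m\big(\prod_jz_{\mu_j}\big)$.
\item[c)] If all $\mu_j$ equal $\mu$ and $m=e(L/F)$ is prime to $e$, then $\Phi_L=\gamma_{m,e}(z_\mu)$.
\end{itemize}
\end{Theorem}

Thus Kottwitz's function is the case $m=0$ of b). Now let $\sS$ be an integral model over $O_E$ of a Shimura variety, with a local model diagram for $\M$, and let $\sS_w$ be its Kottwitz-Rapoport strata. The Hilbert-Siegel varieties with Iwahori level at a totally ramified prime are examples.

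\begin{Theorem}\label{global}
For every finite extension $L/E$ we have
\[
q^d\vol_L\sS(O_L)=\sum_w\phi_L(w)\,\#\sS_w(k).
\]
Fix a finite extension $k$ of the residue field of $K'$. There is a polynomial $V$ such that $q^d\vol_L\sS(O_L)=V(e(L/K))$ for all finite $L/K'$ with residue field $k$, and
\[
V(0)=\sum_{x\in\sS(k)}{\rm tr}^{ss}\big({\rm Frob}_x\mid R\Psi_{\sS\otimes O_{K'}}\bar{\mathbb Q}_\ell\big).
\]
\end{Theorem}

To prove these results we attach an element $\Phi_D\in\HH$, for every value of $\kappa$, to any reduced curve germ $D$ on a regular surface whose branches are labelled by minuscule coweights. We then determine how $\Phi_D$ changes under a blow-up. Wild ramification affects only the sequence of blow-ups.

Several ideas come from earlier work. A) The iteration of ${\rm SL}_2(\ZZ)$-twists in our recursion is modelled on the knot invariants of Cherednik and Danilenko \cite{CD}. In type A, Cherednik and Philipp \cite{CP} conjectured that these invariants count modules over plane curve singularities, and Kivinen and Tsai \cite{KT} related them to tame orbital integrals. B) Induction on blow-ups was used for link invariants by Maulik \cite{Ma}. C) Kapranov \cite{Ka} obtained $\HH$ from intertwining integrals over two-dimensional local fields, and such integrals are our tool in \S\ref{rankone}. D) The measure is the one that defines Hecke operators on half-densities in \cite{BK}, \cite{EFK}. E) The recovery of nearby cycles from volumes over ramified extensions goes back to Denef-Loeser and to \cite{NS}.

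We do not construct regular models. We also do not treat the ramified unitary groups of \cite{BZZ}, which would need a twisted form of $\HH$.

\section{Local models and their volumes}
\subsection{Root data}
We regard $H$ as a group over $\ZZ$, with Lie algebra $\fh$ and Borel subgroup $B=TU$, and we put $\fb={\rm Lie}\,B$. Let $\alpha_1,\dots,\alpha_l$ be the simple roots, $-\alpha_0$ the highest root, and $\rho$ the half sum of the positive roots. The dual Coxeter number is $h^\vee=1-\la\rho,\alpha_0^\vee\ra$. The form
\[
(\lambda,\nu)=\frac1{2h^\vee}\sum_\alpha\la\alpha,\lambda\ra\la\alpha,\nu\ra
\]
on $\Lambda$ satisfies $(\alpha_0^\vee,\lambda)=\la\alpha_0,\lambda\ra$. The simple affine roots are $a_i(\lambda)=\la\alpha_i,\lambda\ra+\delta_{i0}$, with reflections $r_i\in\wt W=\Lambda\rtimes W$. We write $t(\lambda)$ for a translation, and $\Omega$ for the group of elements of length zero. Over a discretely valued field with uniformizer $x$, we represent $t(\lambda)$ by $x^{-\lambda}$. Points of affine flag varieties will be written as cosets $Ih$, so that groups act on the right.

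Let $\mu$ be dominant and minuscule. Let $P_\mu\supset T$ be the parabolic subgroup whose roots satisfy $\la\alpha,\mu\ra\le0$, and put $\cF_\mu=P_\mu\backslash H$. It has dimension $d_\mu=\la2\rho,\mu\ra=h^\vee(\mu,\mu)$. If $O$ is a complete discrete valuation ring with uniformizer $f$, the cosets $H(O)h\subset H(O)f^{-\mu}H(O)$ correspond to the points $\xi$ of $\cF_\mu$ over the residue field. For $\cV_0=\fh\otimes O$ and $\cV=\Ad(h^{-1})\cV_0$ we have
\begin{equation}\label{tangent}
\cV_0/(\cV_0\cap\cV)=\fh/\fp_\xi,\qquad \cV/(\cV_0\cap\cV)=f^{-1}\fu_\xi .
\end{equation}
Here $\fp_\xi$ and $\fu_\xi$ are the Lie algebras of the stabilizer of $\xi$ and of its unipotent radical. The first quotient is the tangent space of $\cF_\mu$ at $\xi$.

\subsection{Local models}
Let $\pi$ be a uniformizer of $K$, with Eisenstein polynomial $f(u)\in O_F[u]$. Let $\cI$ be the dilatation of $H\times\mathbb A^1$ along $B$ at $u=0$. Consider the ind-scheme whose points in an $O_F$-algebra $A$ are the $\cI$-torsors over $A[u]$ with a trivialization over $A[u][1/f]$. Its geometric generic fiber is the product of the affine Grassmannians of $H$ at the points $u=j(\pi)$. Following \cite{PZ} and \cite{Le}, we let $\M$ be the closure of $\prod_j\cF_{\mu_j}$ in its base change to $O_E$. This is a projective scheme, and $\M(k)\subset I\backslash H(k(\!(u)\!))$ for the standard Iwahori subgroup $I$.

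When $p$ divides $|\pi_1(H)|$, one usually replaces $\M$ by its normalization. This is a universal homeomorphism (cf. \cite{HPR}), so it changes neither $\M(O_L)$ nor $\M(k)$, and we may use either scheme.

\subsection{The measure}\label{measure}
An $A$-point of $\M$ gives two vector bundles over $A[u]$ which agree where $f$ is invertible: the adjoint bundles $\fa$ and $\fa_0$ of the torsor and of the trivial torsor. Define an equivariant line bundle on $\M$ by
\[
\cL=\det{}_A(\fa/f^n\fa_0)\otimes\det{}_A(\fa_0/f^n\fa_0)^{-1},\qquad n\gg0 .
\]
The equivariant line bundles $\det\fu$ and $\det(\fh/\fp)^{-1}$ on $\cF_\mu$ are isomorphic over $\ZZ$. The linear form ${\rm Tr}_{K/F}(\,\cdot\,/f'(\pi))$ identifies $K$-linear duals with $F$-linear duals. Hence \eqref{tangent} identifies the generic fiber of $\cL$ with the square of the canonical bundle. Let $|\ |_L$ be the normalized absolute value of $L$, extended to $\bar L$. We define a measure on $\M(O_L)$ by
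\[
\vol_L=|\pi|_L^{-d/2}\,|\eta|_L^{1/2},
\]
where $\eta$ is any local generator of $\cL$.

\subsection{Integral models of Shimura varieties}
A local model diagram for a scheme $\sS$ of finite type over $O_E$ is a pair of maps $\sS\leftarrow\wt\sS\rightarrow\M$. The first is a torsor under a smooth group scheme $\mathscr G$ with connected fibers, which acts on $\M$ through the Iwahori group scheme. The second is equivariant and smooth of relative dimension $\dim\mathscr G$. See \cite{PR} and \cite{KPZ} for such diagrams for Shimura varieties.

The line bundle $\cL\otimes\omega_{\wt\sS/\M}^{2}\otimes\omega_{\wt\sS/\sS}^{-2}$ descends to $\sS$ and extends the square of the canonical bundle of the generic fiber. It defines $\vol_L$ on $\sS(O_L)$ by the same formula.

\begin{Lemma}\label{transfer}
The set of points of $\sS(O_L)$ above a given $x\in\sS_w(k)$ has volume $q^{-d}\phi_L(w)$.
\end{Lemma}
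\begin{proof}
By Lang's theorem, $x$ lifts to some $\tilde x\in\wt\sS(k)$. The set of $O_L$-points above $\tilde x$ fibers over the set of those above $x$, and also over the set of those above the image of $\tilde x$ in $\M$. Both maps are smooth, so in both cases every fiber has volume $q^{-\dim\mathscr G}$. The claim follows from Fubini's theorem.
\end{proof}

\section{Modifications along curves and double affine Hecke algebras}
In this section and the next, $R$ is a complete regular local ring of dimension two with finite residue field $k$ of cardinality $q$. We fix regular parameters $x,y$, and call $Z_1=\{x=0\}$ and $Z_2=\{y=0\}$ the \emph{axes} of $S=\Spec R$. Put $O_1=R/x$, $O_2=R/y$ and $F_j=\Frac O_j$. We also fix a real number $s$, which stays the same when $R$ is changed, and we put $\kappa=q^{(s-1)h^\vee}$.

\subsection{The algebra}
Let $\RR(\Lambda)$ be the fraction field of $\RR[\Lambda]=\bigoplus\RR X^\lambda$. The group $\wt W$ acts on it: $W$ acts in the usual way, and $t(\nu)$ sends $X^\lambda$ to $\kappa^{(\nu,\lambda)}X^\lambda$. Put $X_i=\kappa^{-\delta_{i0}}X^{\alpha_i^\vee}$, so that $r_i$ sends $X^\lambda$ to $X^\lambda X_i^{-\la\alpha_i,\lambda\ra}$. In the algebra $\RR(\Lambda)\rtimes\wt W$ define, for $0\le i\le l$,
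\begin{equation}\label{DL}
\sI_i=\frac{1-q^{-1}X_i}{1-X_i}\,r_i,\qquad q^{-1}T_i=\sI_i-\frac{(1-q^{-1})X_i}{1-X_i}.
\end{equation}
Let $\HH$ be the subalgebra generated by the $X^\lambda$, the $T_i$ and $\Omega$. We use three results of Cherednik \cite[\S3.2]{Ch}.
\begin{enumerate}
\item The $T_i$ and $\Omega$ generate the Iwahori-Hecke algebra $\cH$ of $\wt W$, with $(T_i-q)(T_i+1)=0$. Let $\lambda\mapsto Y^\lambda$ be the homomorphism with $Y^\lambda=q^{-\la\rho,\lambda\ra}T_{t(\lambda)}$ for dominant $\lambda$. Then $\{X^\lambda T_w\}_{w\in\wt W}$ and $\{X^\lambda T_\sigma Y^\nu\}_{\sigma\in W}$ are bases of $\HH$.
\item The linear map $\iota:X^\lambda T_\sigma Y^\nu\mapsto X^\nu T_{\sigma^{-1}}Y^\lambda$ is an anti-automorphism of $\HH$.
\item The automorphism $\tau_+$ which fixes $\RR(\Lambda)$ and $W$, and sends $t(\nu)$ to $\kappa^{(\nu,\nu)/2}X^\nu t(\nu)$, restricts to an automorphism of $\HH$.
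\end{enumerate}
In the notation of \cite{Ch}, our $\kappa,q,X^\lambda,T_i,\tau_+$ are $q,t,X_{-\lambda},t^{1/2}T_i,\tau_+^{-1}$. We put $\tau_-=\iota\tau_+\iota$ and $z_\mu=\sum_{\lambda\in W\mu}Y^\lambda$, and we note that
\begin{equation}\label{tauS}
\tau_+(\sI_i)=X_i^{-\delta_{i0}}\sI_i .
\end{equation}
We will mostly use the rescaled elements
\[
e_w=q^{-\ell(w)}T_w,\qquad \sx_\lambda=q^{-\la\rho,\lambda\ra}X^\lambda,\qquad \sy_\lambda=q^{-\la\rho,\lambda\ra}Y^\lambda .
\]

Let $I\subset H(F_2)$ be the standard Iwahori subgroup. We identify $\cH$ with the algebra of compactly supported $I$-biinvariant measures on $H(F_2)$, so that $e_w$ is the probability measure on $IwI$. For $g\in I\sigma x^{-\lambda}U(F_2)$ with $\sigma\in W$, put $[g]=e_\sigma\sy_\lambda$. The next lemma is standard.

\begin{Lemma}\label{module}
The average of $[g'g]$ over $g'\in IwI$ is $e_w[g]$.
\end{Lemma}
\begin{proof}
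The finitely supported measures on $I\backslash H(F_2)/U(F_2)$ form a left $\cH$-module, and this action commutes with right translation by the elements $x^{-\lambda}$. Let $o$ be the point mass at $1$. For dominant $\lambda$ we have $\sy_\lambda=e_{t(\lambda)}$ and $Ix^{-\lambda}I=Ix^{-\lambda}U(O_2)$. Hence $\sy_\lambda o$ is the point mass at $x^{-\lambda}$, first for dominant $\lambda$ and then for all $\lambda$. Since $I\sigma I=I\sigma U(O_2)$, the measure $e_\sigma\sy_\lambda o$ is the point mass at $\sigma x^{-\lambda}$. So $a\mapsto ao$ is an isomorphism of $\cH$-modules, with inverse $[\ \cdot\ ]$.
\end{proof}

\subsection{Modifications}\label{modif}
For an irreducible curve $\Gamma\subset S$, let $\hat O_\Gamma$ be the completed local ring at its generic point, with fraction field $\hat K_\Gamma$. Let $J\subset H(\hat O_{Z_1})$ be the inverse image of $B(F_1)$, and put $\cI(R)=H(R)\cap J$. Define a homomorphism $\theta:J\to\Lambda$ by requiring that the image of $g$ in $T(F_1)$ lie in $y^{-\theta(g)}T(O_1)$.

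A \emph{modification} is an element of the restricted product
\[
\cX=J\backslash H(\hat K_{Z_1})\times\prod\nolimits'_{\Gamma\ne Z_1,Z_2}H(\hat O_\Gamma)\backslash H(\hat K_\Gamma).
\]

\begin{Lemma}
The natural map $\cI(R)\backslash H(R_{(y)})\to\cX$ is bijective.
\end{Lemma}
\begin{proof}
Injectivity holds because $R$ is normal. By Beauville-Laszlo gluing, a modification defines a generically trivialized $H$-torsor on the punctured spectrum. Torsors under reductive groups extend uniquely across the closed points of a regular surface \cite[Th.~6.13]{CS}. The extension is trivial, by Lang's theorem and Hensel's lemma. Finally, $H(R)$ acts transitively on $(B\backslash H)(F_1)=(B\backslash H)(O_1)$, which accounts for the Borel reduction along $Z_1$.
\end{proof}

We write $h$ both for a modification and for a representative in $H(R_{(y)})$. Its reduction $\bar h\in H(F_2)$ gives two invariants: the element $w(h)\in\wt W$ with $\bar h\in Iw(h)I$, and $[h]:=[\bar h]\in\cH$.

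All the integrands below are locally constant, for the following reason. They do not change when $h$ is multiplied on the right by an element of $H(R)$ which lies in $B$ along both axes. Choose $g\in xyR$, non-zero and vanishing to high order on the support of $h$. The group $\prod_{\Gamma\subset\{g=0\}}H(\hat O_\Gamma)$ acts on the orbit of $h$ through $H(A)$, where $A$ is the total ring of fractions of $R/g$. The ring $A$ is locally compact, $R/g$ is open in it, and $H(R)\to H(R/g)$ is surjective. So every element of $H(A)$ close to $1$ comes from $H(R)$.

\subsection{The element attached to a curve}
A \emph{labelled curve} is a reduced curve $D=\{f=0\}\subset S$ which contains neither axis, together with a dominant minuscule or zero coweight $\mu_b$ for each branch $D_b$. Put $d_b=d_{\mu_b}$ and
\[
N_0(D)=\sum_bd_b\,{\rm mult}(D_b),\qquad N_j(D)=\sum_bd_b\,(D_b\cdot Z_j)\quad(j=1,2).
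\]
Let $L_b$ be the function field of $D_b$, which is a local field, and put $\cF_D=\prod_b\cF_{\mu_b}(O_{L_b})$. Let $d\xi$ be the product of the canonical measures of these smooth schemes. Thus a residue disc in the factor $b$ has volume $(\#k_{L_b})^{-d_b}$.

A point $\xi\in\cF_D$ defines a modification $h_\xi$, with component $\xi_b$ at $D_b$ and trivial component elsewhere. In particular $h_\xi\in J$. Define $\theta_1,\theta_2\in\Lambda$ and $\sigma\in W$, depending on $\xi$, by
\[
\theta_1=\theta(h_\xi),\qquad [h_\xi]=e_\sigma\sy_{\theta_2}.
\]

We need one more invariant. Let $\cV_0=\fh\otimes R$ and $\cV=\Ad(h_\xi^{-1})\cV_0$. The modules $\cT=\cV_0/(\cV_0\cap\cV)$ and $\cT'=\cV/(\cV_0\cap\cV)$ have no embedded primes. By \eqref{tangent} they are lattices in the same spaces as
\[
\cT_\circ=\bigoplus_b(\fh\otimes O_{L_b})/\fp_{\xi_b},\qquad \cT'_\circ=\bigoplus_b\mathfrak c\,f^{-1}\fu_{\xi_b},
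\]
where $\mathfrak c\subset\prod_bO_{L_b}$ is the conductor of $R/f$. Writing $(\ :\ )$ for the relative length of $R$-modules, we put
\[
\delta(\xi)=(\cT_\circ:\cT)+(\cT':\cT'_\circ).
\]
Both $\delta$ and $d\xi$ are invariant under $H(R)$.

\begin{Definition}
We set
\[
\Phi^\circ_D=\int_{\cF_D}q^{s\delta/2}\,\sx_{\theta_1}e_\sigma\sy_{\theta_2}\,d\xi\in\HH,\qquad
\Psi^\circ_D=\int_{\cF_D}q^{s\delta/2}\,\sy_{\theta_2}\,d\xi,
\]
and $\Phi_D=q^{(N_1(D)+N_2(D))/2}\Phi_D^\circ$, $\Psi_D=q^{N_2(D)/2}\Psi_D^\circ$. For the empty curve these all equal $1$.
\end{Definition}

Let $\varepsilon$ be the linear map on $\HH$ given by $\varepsilon(\sx_\lambda e_\sigma\sy_\nu)=\sy_\nu$.

\begin{Lemma}\label{basic}
a) $\Phi_D^\circ=\int q^{s\delta/2}\,\sx_{\theta_1}e_{w(h_\xi)}\,d\xi$.

b) Exchanging the two axes replaces $\Phi_D$ by $\iota(\Phi_D)$.

c) $\Psi_D=q^{-N_1(D)/2}\varepsilon(\Phi_D)$. It is $W$-invariant and does not depend on $Z_1$.

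d) If $D$ is regular and transversal to $Z_2$, with label $\mu$, then $\Psi_D=z_\mu$.
\end{Lemma}
\begin{proof}
a) The group $\cI(R)$ preserves $d\xi$, $\delta$ and $\theta_1$, and it maps onto $I$. Average over it and apply Lemma \ref{module} with $g=1$.

b) Write $\bar h_\xi\in\bar g\,x^{-\theta_2}U(F_2)$ with $g\in H(R)$, whose image in $H(k)$ lies in $B\sigma B$. Then $g^{-1}h_\xi$ is a representative for the exchanged axes. Its reduction modulo $x$ lies in $g^{-1}T(O_1)y^{-\theta_1}U(F_1)$. So its invariants are $(\theta_2,\sigma^{-1},\theta_1)$, and $\delta$ is unchanged.

c) The formula is clear. The image of $q^{s\delta/2}d\xi$ in $H(O_2)\backslash H(F_2)$ is right $H(O_2)$-invariant and does not involve $Z_1$. Its Satake transform is $\Psi_D^\circ$.

d) Here the modifications are $f^{-\mu}g$ with $g\in H(R)$, and $\delta=0$. For $\lambda\in W\mu$, we have $\theta_2=\lambda$ exactly when $\xi$ reduces into the corresponding Schubert cell of $\cF_\mu$, which has dimension $\la\rho,\mu+\lambda\ra$. Hence $\Psi_D^\circ=\sum_\lambda q^{\la\rho,\mu+\lambda\ra-d_\mu}\sy_\lambda=q^{-d_\mu/2}z_\mu$.
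\end{proof}

\section{The blow-up formula}
We first deduce the formula from three propositions, and then prove these in turn.

\subsection{The main result}\label{mainsec}
Let $\wt S\to S$ be the blow-up of the closed point, with exceptional curve $C\cong\mathbb P^1_k$. The strict transforms $\wt Z_1,\wt Z_2$ meet $C$ in points $c_1,c_2$. For a closed point $c\in C$, let $R_c$ be the completed local ring of $\wt S$, and let $D_c$ be the germ of the strict transform of $D$, with the inherited labels. We use the axes $(\wt Z_1,C)$ at $c_1$ and $(C,\wt Z_2)$ at $c_2$. At any other point the second axis is $C$, and the first is any axis not contained in $D_c$. Let $\Psi^{[r]}$ denote the image of $\Psi$ under $Y^\lambda\mapsto Y^{r\lambda}$.

\begin{Theorem}\label{blowup}
For every labelled curve $D$,
\[
\Phi_D=q^{(1-s)N_0(D)/2}\;\tau_+(\Phi_{D_{c_1}})\cdot\prod_{c\ne c_1,c_2}\tau_+\big(\Psi_{D_c}^{[\deg c]}\big)\cdot\tau_-(\Phi_{D_{c_2}}).
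\]
\end{Theorem}

Together with Lemma \ref{basic} c) and d), this computes $\Phi_D$ in finitely many steps. Indeed, after finitely many blow-ups all germs are regular. After one more, a regular germ is transversal to $C$. Then either Lemma \ref{basic} d) applies, or the germ passes through $c_j$ and its order of contact with $Z_j$ has dropped by one.

The strict transform of an irreducible curve of $S$ is finite over $S$, as are its infinitesimal neighborhoods. Since $R$ is complete, they are complete local schemes. Conversely, every irreducible curve of $\Spec R_c$ other than $C$ is finite over $S$. So the irreducible curves of $S$ correspond to those of the various $\Spec R_c$ other than $C$, with the same rings $\hat O_\Gamma$. We obtain decompositions
\[
\cX=\prod\nolimits'_c\cX_c,\qquad \cF_D=\prod_c\cF_{D_c},
\]
and the second one respects the measures. The factor $\cX_{c_1}$ is the set of modifications for $R_{c_1}$, with the parameters $\tilde x=x/y$ and $y$.

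Let $\wt\cI$ be the dilatation of $H_{\wt S}$ along $B$ over $\wt Z_1\sqcup\wt Z_2$. Its torsors are the $H$-torsors with a Borel reduction along these two curves. Each $h\in\cX$ defines an $\wt\cI$-torsor $\cE(h)$ on $\wt S$, by making no modification at the generic points of $C$ and $\wt Z_2$. We attach the following invariants to $h$.

Let $\tilde h$ be a representative of its component in $\cX_{c_1}$. Then $h\tilde h^{-1}\in J$, and we put $\Delta(h)=\theta(h\tilde h^{-1})$. Let $\tilde\theta_2(h)\in\Lambda$ be the invariant $\theta_2$ along $\wt Z_2$, computed over $R_{c_2}$. For a vector bundle $\cV$ on $\wt S$, put $\overline\cV=H^0(\wt S\setminus C,\cV)$ and
\[
\chi(\cV)=\len\big(\overline\cV/H^0(\wt S,\cV)\big)+\len H^1(\wt S,\cV).
\]
Let $\chi(h)$ be this number for the adjoint bundle of the $H$-torsor underlying $\cE(h)$. Finally put
\[
\sm(h)=q^{s\chi(h)/2}\,\sx_{\Delta(h)},\qquad \Xi(h)=\sm(h)\,[h]\in\HH .
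\]

\begin{Proposition}\label{defect}
For $\xi=(\xi_c)\in\cF_D$, put $\tilde\delta(\xi)=\sum_c\deg(c)\,\delta(\xi_c)$. Then
\[
\delta(\xi)=\tilde\delta(\xi)+\chi(h_\xi)-N_0(D).
\]
\end{Proposition}

\begin{Proposition}\label{equi}
There is a function $\psi$, from isomorphism classes of $\wt\cI$-torsors on $C$ to $\HH$, with the following property. Let $h\in\cX$, and let $\Sigma\subset C$ be a finite set containing $c_1$, $c_2$ and all $c$ where $h$ has a non-trivial component. Let $\cK\subset\prod_{c\in\Sigma}\wt\cI(R_c)$ be the kernel of restriction to $C$, with its Haar probability measure. Then
\[
\int_\cK\Xi(hg)\,dg=\psi\big(\cE(h)|_C\big)\,\sy_{\tilde\theta_2(h)}.
\]
\end{Proposition}

Let $D'$ be a labelled curve whose strict transform misses $c_1$. For $w\in\wt W$, choose $\tilde h\in\cX_{c_1}$ with $w(\tilde h)=w$, and put
\[
\beta_{D'}(e_w)=\int_{\cF_{D'}}\int_{\cI(R_{c_1})}q^{s\tilde\delta(\xi)/2}\;\Xi(\tilde hg,\xi)\,dg\,d\xi ,
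\]
where $dg$ has total mass one. The measure $q^{s\tilde\delta/2}dg\,d\xi$ is invariant under $\cK$. So Proposition \ref{equi} shows that the integral depends on $\tilde h$ only through $w$. We extend $\beta_{D'}$ to a left $\RR[\Lambda]$-linear map $\HH\to\HH$.

\begin{Proposition}\label{intertwine}
We have $\beta_{D'}(a)=\tau_+(a)\,\beta_{D'}(1)$ for all $a\in\HH$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{blowup}]
Write $\Phi^*_D=q^{sN_0(D)/2}\Phi_D^\circ$. Let $D'$ consist of the branches of $D$ whose strict transforms miss $c_1$, and $D''$ of those whose strict transforms miss both $c_1$ and $c_2$.

We have $\theta_1(\xi)=\theta_1(\xi_{c_1})+\Delta(h_\xi)$. By Proposition \ref{defect},
\[
\Phi^*_D=\int_{\cF_D}q^{s\tilde\delta(\xi)/2}\,\sx_{\theta_1(\xi_{c_1})}\,\Xi(h_\xi)\,d\xi .
\]
Average over $\cI(R_{c_1})$ and use Lemma \ref{basic} a). This gives $\Phi_D^*=\beta_{D'}(\Phi^\circ_{D_{c_1}})$, and likewise $\Phi^*_{D'}=\beta_{D'}(1)$. By Proposition \ref{intertwine},
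\[
\Phi^*_D=\tau_+(\Phi^\circ_{D_{c_1}})\,\Phi^*_{D'}.
\]
Apply this identity to $D'$ with the axes exchanged, and then apply $\iota$. By Lemma \ref{basic} b) we get
\[
\Phi^*_{D'}=\Phi^*_{D''}\;\tau_-(\Phi^\circ_{D_{c_2}}).
\]

To compute $\Phi^*_{D''}$, let $\mathbb A$ be the ring of adeles of $k(C)$. Let $\mathbf K\subset H(\mathbb A)$ be the product of the Iwahori subgroups at $c_1,c_2$ and of the standard maximal compact subgroups elsewhere. We view $\psi$ as a function on $\mathbf K\backslash H(\mathbb A)/H(k(C))$, with constant term
\[
\psi_U(g)=\int_{U(\mathbb A)/U(k(C))}\psi(gu)\,du,
\]
where $du$ has total mass one. Let $\mathbf m$ be a compactly supported $\mathbf K$-biinvariant measure on $H(\mathbb A)$. Since $H^1(C,\cO)=0$, we have $U(\mathbb A)=(U(\mathbb A)\cap\mathbf K)\,U(k(C))$. So the function $u\mapsto\int\psi(gu)\,d\mathbf m(g)$ is constant on $U(\mathbb A)$, and therefore
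\[
\int\psi\,d\mathbf m=\int\psi_U\,d\mathbf m .
\]
The function $\psi_U$ is right invariant under $U(\mathbb A)$ and $T(k(C))$, and ${\rm Pic}\,C=\ZZ$. Hence, if $g$ is trivial at $c_2$, the value $\psi_U(g)$ depends only on two invariants of the Iwasawa decomposition of $g$: the element $\sigma\in W$ at $c_1$, and the total degree $\lambda=\sum_c\deg(c)\lambda_c$. We record this pair as $e_\sigma\sy_\lambda$.

By Proposition \ref{equi}, $\Phi^*_{D''}=\int\psi\,d\mathbf m$, where $\mathbf m$ is the product of the spherical measures attached to the $D_c$, $c\neq c_1,c_2$, in the proof of Lemma \ref{basic} c). The distribution of $(\sigma,\lambda)$ under $\mathbf m$ is recorded by the element
\[
a=\prod_{c\neq c_1,c_2}(\Psi^\circ_{D_c})^{[\deg c]}\in\cH .
\]
By Lemma \ref{module}, we get the same distribution from $a$ itself, viewed as a measure at $c_1$. The integral of $\psi$ against that measure is $\beta_\emptyset(a)$. Since $\beta_\emptyset(1)=1$, we conclude that $\Phi^*_{D''}=\tau_+(a)$.

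It remains to compare normalizations. This follows from
\[
N_j(D)=N_j(D_{c_j})+N_0(D),\qquad N_0(D)=N_1(D_{c_2})+\sum_{c\ne c_2}\deg(c)\,N_2(D_c).\qedhere
\]
\end{proof}

\subsection{Length calculations}
\begin{Lemma}\label{index}
Let $\cV\subset\cV'$ be vector bundles on $\wt S$ which agree at the generic point of $C$. Then
\[
\chi(\cV')-\chi(\cV)=\big(\overline{\cV'}/\overline\cV:H^0(\cV'/\cV)\big).
\]
\end{Lemma}
\begin{proof}
The sheaf $\cV'/\cV$ has affine support and no embedded points. Both modules on the right contain $Q=H^0(\cV')/H^0(\cV)$. By the snake lemma, the colength of $Q$ in the first is $\len(\overline{\cV'}/H^0(\cV'))-\len(\overline\cV/H^0(\cV))$. By the cohomology sequence, its colength in the second is $\len H^1(\cV)-\len H^1(\cV')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{defect}]
Form $\cV_0$ and $\cV$ on $\wt S$, and let $\wt\cT,\wt\cT',\wt\cT'_\circ$ be the resulting lattices, summed over $c$. The lattice $\cT_\circ$ does not change. The sheaf $\cV_0\cap\cV$ is reflexive, hence a vector bundle, and $\chi(\cV_0)=0$. Lemma \ref{index} gives
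\[
(\cT:\wt\cT)=-\chi(\cV_0\cap\cV),\qquad(\cT':\wt\cT')=\chi(h_\xi)-\chi(\cV_0\cap\cV).
\]
Thus $\delta=\tilde\delta+\chi(h_\xi)+(\wt\cT'_\circ:\cT'_\circ)$.

Let $n$ be the multiplicity of $D$ and let $z$ be a local equation of $C$. The strict transform has equation $z^{-n}f$. By adjunction, its conductor is $z^{1-n}\mathfrak c$. So $\wt\cT'_\circ=z\cT'_\circ$, and the last term equals $-N_0(D)$.
\end{proof}

\subsection{Equidistribution}
\begin{proof}[Proof of Proposition \ref{equi}]
The group $\cK$ preserves $\tilde\theta_2$. We claim that $\Xi(h)\,\sy_{-\tilde\theta_2(h)}$ depends only on the isomorphism class of $\cE(h)$. Indeed, the torsor on $S$ and its two Borel reductions are the unique extensions of those on $\wt S\setminus C$. The element $\sigma$ is the relative position of the two reductions at the closed point. The coweights $\Delta$ and $\theta_2-\tilde\theta_2$ compare the $T$-torsors on $Z_j$ and on $\wt Z_j\cong Z_j$, which agree generically. Finally, $\chi(h)$ is defined in terms of $\cE(h)$.

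Let $C_n$ be the divisor $nC$. The sets of isomorphisms between torsors on $C_n$ are finite. So, by compactness and Grothendieck's existence theorem, the class of $\cE(h)$ is determined by the sequence of classes of the $\cE(h)|_{C_n}$. It therefore suffices to show that, for random $g\in\cK$, the distribution of this sequence for $hg$ depends only on the class of $\cE(h)|_C$.

Let $\fa$ and $\fa_0$ be the adjoint bundles on $C$ of $\cE(h)$ and of the trivial $\wt\cI$-torsor. Since $\cO(-C)|_C=\cO(1)$, the lifts of $\cE(hg)|_{C_n}$ to $C_{n+1}$ form a principal homogeneous space under the finite group $H^1(C,\fa(n))$. Let $\cK_n\subset\cK$ be the kernel of restriction to $C_n$. Multiplying $g$ by an element of $\cK_n$ does not change the torsor on $C_n$. It changes the lift through the homomorphism
\[
\cK_n/\cK_{n+1}=\bigoplus_{c\in\Sigma}\fa_0(n)\otimes\hat\cO_{C,c}\longrightarrow H^1(C,\fa(n))
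\]
given by the adelic description of $H^1$. We have $\fa=\fa_0$ on the affine curve $C\setminus\Sigma$, so the cokernel is a quotient of $H^1(C,\fa_0(n))$. This group vanishes for $n\ge1$, because $\fa_0$ is a sum of copies of $\cO$ and $\cO(-c_1-c_2)$.

Hence, given the torsor on $C_n$, the torsor on $C_{n+1}$ is uniformly distributed among its lifts. This rule involves neither $h$ nor $\Sigma$, and the claim follows by induction on $n$.
\end{proof}

\subsection{Rank one calculations}\label{rankone}
Let $\fa(h)$ be the adjoint bundle of the $\wt\cI$-torsor $\cE(h)$, taken with level structure along $\wt Z_1$ only, and put $\chi_I(h)=\chi(\fa(h))$. Let $\gamma=h\tilde h^{-1}\in J$. The determinant of $\gamma^{-1}$ on $(\fh/\fb)\otimes F_1$ has valuation $-\la2\rho,\Delta(h)\ra$. By Lemma \ref{index}, $\chi(h)=\chi_I(h)+\la2\rho,\Delta(h)\ra$. Thus
\begin{equation}\label{monomial}
\sm(h)=q^{s\chi_I(h)/2}\,q^{(s-1)\la\rho,\Delta(h)\ra}\,X^{\Delta(h)} .
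\end{equation}

\begin{proof}[Proof of Proposition \ref{intertwine}]
Write $\beta=\beta_{D'}$. Since $\beta$ is $\RR[\Lambda]$-linear, it suffices to prove that $\beta(ae_w)=\tau_+(a)\beta(e_w)$ for $a\in\Omega$ and for $a=e_{r_i}$. In both cases we change only the component of $h$ at $Z_1$, and we compare the effects over $R$ and over $R_{c_1}$. Write $\Delta=\Delta(h)$.

\emph{Elements of length zero.} Let $\omega=t(\nu)\sigma\in\Omega$. Its representatives $x^{-\nu}\sigma$ and $\tilde x^{-\nu}\sigma$ normalize $J$ and differ by $y^{-\nu}\in J$. So the modification $h'=x^{-\nu}\sigma h$ is represented at $c_1$ by $\tilde h'=\tilde x^{-\nu}\sigma\tilde h$. We find
\[
[h']=\omega[h],\quad w(\tilde h')=\omega\,w(\tilde h),\quad \Delta(h')=\nu+\sigma\Delta,\quad \fa(h')=\fa(h).
\]
Since $\omega$ has length zero, $\nu$ is dominant and minuscule, and $\rho-\sigma\rho$ is the sum of the roots $\alpha$ with $\la\alpha,\nu\ra=1$. Therefore
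\[
\la\rho,\nu+\sigma\Delta-\Delta\ra=h^\vee\big(\tfrac12(\nu,\nu)+(\nu,\sigma\Delta)\big).
\]
On the other hand, $\tau_+(\omega)X^\Delta=\kappa^{(\nu,\nu)/2+(\nu,\sigma\Delta)}X^{\nu+\sigma\Delta}\omega$. By \eqref{monomial} we get $\Xi(h')=\tau_+(\omega)\,\Xi(h)$, and integration gives the claim.

\emph{Simple reflections.} Fix $0\le i\le l$. Let $\varphi:{\rm SL}_2\to H$ be the homomorphism over $R[1/x]$ attached to the affine root $a_i$. It sends the upper unipotent matrix with entry $v$ to $u_{\alpha_i}(x^{\delta_{i0}}v)$. For $v\in F_1$, put $n(v)=\max(0,-{\rm val}\,v)$ and
\[
g_v=\varphi\begin{pmatrix}0&-1\\1&v\end{pmatrix}\ \text{ if }n(v)=0,\qquad
g_v=\varphi\begin{pmatrix}1&0\\v^{-1}&1\end{pmatrix}\ \text{ if }n(v)>0,
\]
where the entries are lifted to $R$. In both cases
\begin{equation}\label{bruhat}
g_v\in\ker(\theta)\cdot y^{-n(v)\alpha_i^\vee}\cdot\varphi\begin{pmatrix}0&-1\\1&v\end{pmatrix}.
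\end{equation}
The modifications $h'=g_vh$ are exactly those which agree with $h$ away from $Z_1$ and are in relative position $r_i$ to $h$ at $Z_1$. Give $F_1$ the Haar measure for which $O_1$ has volume one. If $n(v)>0$, then $[h']=[h]$. The average of $[h']$ over $v\in O_1$ is $e_{r_i}[h]$, by Lemma \ref{module}. By \eqref{DL}, we get an identity of Laurent series in $X_i$:
\begin{equation}\label{integral}
\int_{F_1}(q^{-1}X_i)^{n(v)}[h']\,dv=\Big(e_{r_i}+(1-q^{-1})\sum_{n\ge1}X_i^n\Big)[h]=\sI_i\,[h].
\end{equation}

Make the same construction over $R_{c_1}$, with $\tilde x$ in place of $x$. It parametrizes the same modifications, as $\tilde h'=\tilde g_{\tilde v}\tilde h$. We compare the two parameters in the reductive quotient of the parahoric subgroup $J\cup Jr_iJ$. There $\gamma$ is the product of $y^{-\Delta}$ and an element of $\ker\theta$, and the latter changes $v$ by an affine isometry. Moreover $\varphi=\tilde\varphi\circ\Ad({\rm diag}(y^{\delta_{i0}},1))$. Put $m=a_i(\Delta)$. Then $\tilde v=y^m(bv+b')$ with $b\in O_1^\times$ and $b'\in F_1$ independent of $v$. Using \eqref{bruhat} to compute $\Delta(h')=\theta(g_v\gamma\tilde g_{\tilde v}^{-1})$, we obtain
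\[
d\tilde v=q^{-m}dv,\qquad \Delta(h')=\Delta+r\alpha_i^\vee,\qquad\text{where } r=n(v)-n(\tilde v)-m .
\]

The bundles $\fa(h)$ and $\fa(h')$ lie in a common vector bundle, given at $Z_1$ by the Lie algebra of the parahoric subgroup. The two quotients have rank one on $Z_1$, and $J$ acts on them through $-\alpha_i$. So for $h$, the quotient lattice on $S$ is $y^{-m}$ times the quotient lattice on $\wt S$, and similarly for $h'$. By Lemma \ref{index},
\[
\chi_I(h)+a_i(\Delta)=\chi_I(h')+a_i(\Delta(h')).
\]
Hence $\chi_I(h')=\chi_I(h)-2r$. Now $\la\rho,\alpha_i^\vee\ra=1-\delta_{i0}h^\vee$, so \eqref{monomial} gives $\sm(h')=\sm(h)(q^{-1}X_i)^r$. Combining this with \eqref{integral} and \eqref{tauS}, we get
\[
\int_{F_1}(q^{-1}X_i)^{n(\tilde v)}\,\Xi(h')\,d\tilde v=\sm(h)X_i^{-m}\sI_i[h]=X_i^{-\delta_{i0}}\sI_i\,\sm(h)[h]=\tau_+(\sI_i)\,\Xi(h).
\]

Finally, integrate this identity as in the definition of $\beta(e_w)$. By the last paragraph of \S\ref{modif}, which applies to all the $h'$ at once, this amounts to taking a finite linear combination. Left multiplication by $\tilde g_{\tilde v}$ commutes with the right action of $\cI(R_{c_1})$. We have $w(\tilde h')=w$ if $n(\tilde v)>0$, while the average of $e_{w(\tilde h')}$ over $\tilde v\in O_1$ is $e_{r_i}e_w$. Hence
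\[
\beta(e_{r_i}e_w)+\frac{(1-q^{-1})X_i}{1-X_i}\,\beta(e_w)=\tau_+(\sI_i)\,\beta(e_w).
\]
After multiplication by $1-X_i$ this is an identity in $\HH$. By \eqref{DL}, it says that $\beta(e_{r_i}e_w)=\tau_+(e_{r_i})\beta(e_w)$.
\end{proof}

\section{Applications}
From now on $s=1$, so that $\kappa=1$.

\subsection{Centrality}
\begin{Proposition}\label{central}
For every labelled curve $D$, the element $\Phi_D$ is central in $\HH$. Moreover $\Phi_D=\prod_b\Phi_{D_b}$ and $\Psi_D=\prod_b\Psi_{D_b}$.
\end{Proposition}
\begin{proof}
Since $\kappa=1$, the ring $\RR[\Lambda]^W$ is central. Applying $\iota$, we see that the $W$-invariant polynomials in $Y$ are central too. The automorphisms $\tau_\pm$ preserve the center. So the first claim follows from Theorem \ref{blowup} and Lemma \ref{basic} c), by induction on the number of blow-ups.

Next we show that $\varepsilon$ is multiplicative on the center. The character $e_w\mapsto1$ of $\cH$ gives a character of $\iota(\cH)$, which sends each $\sx_\lambda e_\sigma$ to $1$. The induced right $\HH$-module is free of rank one over the polynomials in $Y$, and its generator $o$ satisfies $o\Phi=o\,\varepsilon(\Phi)$. For central $\Phi,\Phi'$ we get
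\[
o\,\Phi\Phi'=o\,\varepsilon(\Phi)\Phi'=o\,\Phi'\varepsilon(\Phi)=o\,\varepsilon(\Phi')\varepsilon(\Phi).
\]
Thus the product formula for $\Phi_D$ implies the one for $\Psi_D$. Both now follow by the same induction, applying Theorem \ref{blowup} to $D$ and to each of its branches.
\end{proof}

\subsection{Volumes of local models}
\begin{proof}[Proof of Theorem \ref{main}]
Take $R=O_L[\![u]\!]$, with $x=u$ and with $y$ a uniformizer of $L$. Let $D$ be the curve $f(u)=0$. Its branches correspond to the factors $L_b$ of $K\otimes_FL$, that is, to the ${\rm Gal}(\bar L/L)$-orbits of embeddings $j$. Since $E\subset L$, the coweight $\mu_j$ is constant on each orbit, and this labels $D$. Put $\Phi_L=\Phi_D$. It is central and satisfies a), by Proposition \ref{central}.

By properness, $\M(O_L)=\M(L)=\cF_D$. The ring $R$ is the $f$-adic completion of $O_L[u]$. So the torsor attached to $\xi\in\M(O_L)$ is given by $h_\xi$, and its reduction is $I\bar h_\xi$. We have $N_2(D)=d$ and $q^{N_1(D)}=|\pi|_L^{-d}$.

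We now compare the measures. Under the trace form of \S\ref{measure}, the order $R/f$ is self-dual, so the dual of $\prod_bO_{L_b}$ is $\mathfrak c$. Hence the lattice $\det\cT'_\circ\otimes\det\cT_\circ^{-1}$ defines the measure $d\xi$. The lattice $\det\cT'\otimes\det\cT^{-1}$ is $y^{-\delta}$ times this one. To obtain $\cL_\xi$ from it, we must divide by the relative determinant of $\Ad(h_\xi^{-1})(\fh/\fb)$ and $\fh/\fb$ over $O_1=O_L$, which is $y^{-\la2\rho,\theta_1\ra}$. Therefore
\begin{equation}\label{density}
\vol_L=q^{N_1(D)/2}\,q^{\delta/2-\la\rho,\theta_1\ra}\,d\xi .
\end{equation}
By Lemma \ref{basic} a), $\Phi_L|_{X=1}=q^{d/2}\int e_{w(h_\xi)}\,d\vol_L$. The measure is $\cI(R)$-invariant and the orbit indexed by $w$ has $q^{\ell(w)}$ points. So this integral equals $q^{-d}\sum_w\phi_L(w)T_w$, which proves the formula.

In case b), the branches are the curves $u=j(\pi)$, with equations $x=(\text{unit})\,y^m$. In case c), $f$ is Eisenstein, so $D$ has equation $x^e=(\text{unit})\,y^m$. Consider in general a curve $x^b=(\text{unit})\,y^a$ with $a,b$ coprime and with label $\mu$. If $a>b$, its strict transform lies at $c_1$ and has the same form, with exponents $(a-b,b)$. If $a<b$, it lies at $c_2$ and has exponents $(a,b-a)$. If $a=b=1$, it meets $C$ transversally in a rational point other than $c_1,c_2$. By Theorem \ref{blowup} and Lemma \ref{basic} d), the element attached to this curve is $\gamma_{a,b}(z_\mu)$. This proves c). Since $\gamma_{m,1}=\tau_+^m$, together with a) it also proves b).
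\end{proof}

\begin{Remarks}{\rm
(1) Let $H={\rm PGL}_2$ and $K=F$, and let $\omega$ be the non-trivial element of $\Omega$. Then $q^{1/2}z_\mu=\omega T_1+(T_1+1-q)\omega$ and $\tau_+^m(\omega)=X^{m\mu}\omega$. Moving $X^{m\mu}$ to the left, we find
\[
\sum_w\phi_L(w)T_w=\omega T_1+T_1\omega+(m-1)(q-1)\,\omega .
\]
The last coefficient is $q$ times the volume of the open annulus over a node of the modular curve $X_0(p)$. At $m=0$ it is $1-q$, the trace of Frobenius on the nearby cycles at the node.

(2) The local model at level $H(O_K)$ is treated in the same way. Its determinant bundle defines the measure $q^{\delta/2}d\xi$, so the analogue of $\phi_L$ is the spherical function with Satake transform $q^{d/2}\Psi_D$. For example, take a ramified Hilbert modular surface and $e(L/F)=3$. Then $q\Psi_D=qz_\mu^2-1-q^{-1}$, and the value at the singular point is $q-q^{-1}$. This agrees with direct integration on the chart $bc=f(a)$.
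}\end{Remarks}

\subsection{Volumes of Shimura varieties}
\begin{proof}[Proof of Theorem \ref{global}]
The first formula is Lemma \ref{transfer}. For the second, write $z=\prod_jz_{\mu_j}=\sum_{v\in\wt W}f_v\,v$ and $v=\sum_wg_{v,w}T_w$, where the sums are finite and $f_v,g_{v,w}\in\RR(\Lambda)$. For every integer $m$, the coefficient of $T_w$ in $\tau_+^m(z)$ is
\[
\sum_vf_v\,g_{v,w}\,X^{m\,v(0)},
\]
and it lies in $\RR[\Lambda]$. Substitute $X^\lambda=\exp(t\la\eta,\lambda\ra)$ for a generic linear form $\eta$, and take the constant term of the Laurent expansion at $t=0$. This shows that its value at $X=1$ is a polynomial in $m$.

By Theorem \ref{main} b), $\phi_L(w)$ is therefore the value at $m=e(L/K)$ of a polynomial which depends only on $w$ and $q$. Its value at $m=0$ is the coefficient of $T_w$ in $q^{d/2}z$. By the test function theorem for Weil restrictions \cite{HR} (see also \cite{Le}), applied over $K'$, this coefficient is the semisimple trace of Frobenius on the nearby cycles of $\M\otimes O_{K'}$ at a $k$-point of the orbit $w$. Nearby cycles commute with smooth pullback, so summing over $\sS(k)$ gives the stated value of $V(0)$.
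\end{proof}

\end{document}
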